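\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{THM}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title{Currents, the Levi Problem and Transcendental Leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Levi problem on arbitrary compact K\"ahler surfaces, with no
regularity assumption on the boundary. We prove that a locally Stein open set
is a modification of a Stein space unless its boundary supports a closed
positive current of non-positive self-intersection. The result applies to the
complement of the closure of a leaf of a holomorphic foliation with arbitrary
singularities.
\end{abstract}

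\maketitle
\tableofcontents

\section{Introduction and Statement of Results}

Let $X$ be a connected compact K\"ahler surface. An open set $\Omega\subset X$
is \emph{locally Stein} if every point of $X$ has a neighborhood whose
intersection with $\Omega$ is Stein. It is a \emph{modification of a Stein
space} if it becomes Stein after contracting finitely many compact curves.
Equivalently, it has a continuous exhaustion which is strictly plurisubharmonic
(psh) outside a compact set \cite{Gr58,Na}. The Levi problem asks when the first
property implies the second.

This question lies behind the study of transcendental leaves. The closure of a
leaf in $\mathbb P^2$ meets every curve because the complement of a curve is
Stein. Pereira \cite{Pe} looked for a substitute for this fact on other
manifolds, and used flat divisors to bound the number of hypersurfaces which the
closure of a transcendental leaf can miss. On a surface the whole complement of
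such a closure is locally Stein, so the Levi problem asks for a much finer
description of the same set.

There are two classical obstructions. One comes from curves of negative
self-intersection. The other comes from Levi-flat hypersurfaces as in Grauert's
example \cite{Gr63}, such as those attached to flat divisors. Both put on the
boundary a closed positive current of non-positive self-intersection. Our main
result says that every obstruction does.

\begin{THM}\label{T:Levi}
Let $X$ be a compact K\"ahler surface and let $\Omega\neq\emptyset,X$ be a
locally Stein open subset. Then at least one of the following holds.
\begin{enumerate}
\item $\Omega$ is a modification of a Stein space.
\item $\partial\Omega$ contains an irreducible compact curve of negative
self-intersection.
\item $\partial\Omega$ supports a closed positive current $T\neq0$ whose class
is nef and has square zero. Moreover, every positive $dd^c$-closed current
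supported on $\partial\Omega$ is closed and cohomologous to a multiple of $T$.
\end{enumerate}
\end{THM}

Nothing is assumed about the regularity of $\partial\Omega$, the curvature of
$X$, or the existence of psh functions on $\Omega$. For arbitrary boundaries the
Levi problem was solved on projective spaces by Fujita \cite{Fu} and Takeuchi
\cite{Ta64}, on homogeneous manifolds by Hirschowitz \cite{Hi}, and recently on
generalized Hirzebruch manifolds \cite{IMS}. These results depend on positive
curvature or on symmetries. On general manifolds, Elencwajg \cite{El} assumes a
strictly psh function near the boundary, and Diederich and Ohsawa \cite{DO} treat
real analytic boundaries in surfaces. The closest result is due to Sibony
\cite{Si}: a smoothly bounded pseudoconvex domain is a modification of a Stein
space if its boundary supports no positive $dd^c$-closed current. Such currents
are abundant, since the closure of any leaf supports one. The point of
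Theorem~\ref{T:Levi} is that only the \emph{closed} ones matter. In particular
it can be applied after a purely cohomological verification.

\begin{THM}\label{T:coh}
Let $X$ and $\Omega$ be as in Theorem~\ref{T:Levi}.
\begin{enumerate}
\item If $h^{1,1}(X)=1$ then $\Omega$ is Stein.
\item If some K\"ahler form is exact near $\partial\Omega$, for instance if the
\v Cech group $\check H^2(\partial\Omega,\mathbb R)$ vanishes, then $\Omega$ is a
modification of a Stein space.
\end{enumerate}
\end{THM}

Thus the theorem of Fujita and Takeuchi holds on every fake projective plane.
Our last result concerns foliations. A current is called \emph{invariant} if it
is closed, positive and directed by the foliation.

\begin{THM}\label{T:leaves}
Let $\cF$ be a singular holomorphic foliation of a compact K\"ahler surface $X$,
and let $K\neq\emptyset,X$ be the closure of a union of leaves. Suppose that $K$
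supports no non-zero invariant current of non-positive self-intersection. Then
$X\setminus K$ is a modification of a Stein space. In particular, only finitely
many irreducible curves miss $K$, they can be contracted, and the closure of
every transcendental leaf meets $K$.
\end{THM}

Brunella \cite{Br} proved convexity of the complement when $K$ avoids the
singularities and the normal bundle is positive. Canales Gonz\'alez \cite{Ca}
treated real analytic Levi-flat hypersurfaces without transverse invariant
measure. Deroin, Dupont and Kleptsyn \cite{DDK} treated the limit set of a
foliation with hyperbolic singularities and no invariant current, provided that
this set is thin, for instance of measure zero. Theorem~\ref{T:leaves} needs no
hypothesis on the singularities or on the size of $K$.

The proofs just mentioned construct a positively curved metric on the normal
bundle. A general boundary has no normal bundle. We use instead the Lorentzian
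intersection form on $dd^c$-closed currents, due to Forn\ae ss and Sibony
\cite{FS} and, for smooth forms, to Buchdahl \cite{Bu}, together with Lamari's
duality \cite{La}. The difficult case is that of a non-closed current $S$ of
square zero on $\partial\Omega$. We add to $S$ a perturbation which vanishes on a
large part of $\Omega$ and makes the square positive. A Monge--Amp\`ere equation
gives a first perturbation, which is too costly by a constant factor
(Section~\ref{S:barrier}). Two successive improvements make its cost negligible
(Section~\ref{S:key}).

Theorem~\ref{T:Levi} is not an equivalence. Alternatives (2) and (3) may occur
with or without (1), and we do not decide which domains satisfying them are
holomorphically convex.

\section{Pluriclosed currents on K\"ahler surfaces}

Fix a K\"ahler form $\omega$ with $\int_X\omega^2=1$. Distances, the balls
$B(x,r)$ and the Sobolev space $H^1=W^{1,2}(X)$ refer to $\omega$. We write
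$dd^c=i\partial\bar\partial$ and $df\wedge d^cf=i\partial f\wedge\bar\partial f$.
Unless stated otherwise, forms and currents are real of type $(1,1)$. We call
them \emph{pluriclosed} if they are $dd^c$-closed. For a positive current $T$ put
$\sigma_T=T\wedge\omega$ and $\|T\|=\sigma_T(X)$. On an open set where
$dd^c\psi$ is bounded below by a smooth form, $\psi$ denotes its upper
semicontinuous representative.

\subsection{The intersection form}
By the $\partial\bar\partial$-lemma a pluriclosed current can be written
$\Theta=\theta+(d\xi)^{1,1}$, with $\theta$ a harmonic form and $\xi$ a real
current of degree one. The form $\theta$ and the current $\beta=(d\xi)^{2,0}$
depend only on $\Theta$. The current $\Theta$ is closed if and only if $\beta=0$,
and $dd^c$-exact if and only if $\theta$ and $\beta$ both vanish. We say that
$\Theta$ has \emph{finite energy} if $\beta\in L^2$. Let $\cH$ be the space of
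these currents modulo $dd^c$-exact ones, normed by the $L^2$ norms of $\theta$
and $\beta$. Following \cite{FS}, set
\[
Q(\Theta,\Theta')=\int\theta\wedge\theta'-2\operatorname{Re}\int\beta\wedge\overline{\beta'},
\qquad Q(\Theta)=Q(\Theta,\Theta).
\]
By Stokes' theorem $Q(\Theta,\Theta')=\int\Theta\wedge\Theta'$ when one of the two
is smooth. By the Hodge index theorem $Q$ is negative definite on $\omega^\perp$.
Hence the cone
\[
\cC=\{\Theta\in\cH:\ Q(\Theta)>0,\ Q(\Theta,\omega)>0\}
\]
has the usual properties of a light cone. Its closure is self-dual, and two
non-zero elements of $\overline{\cC}$ have positive product unless they are
proportional and of square zero.

Let $P_t$ be the heat semigroup of the Hodge Laplacian. It commutes with
$\partial$ and $\bar\partial$. It fixes $\theta$ and replaces $\beta$ by
$P_t\beta$. So $P_t\Theta\to\Theta$ in $\cH$ and $Q(P_t\Theta)\geq Q(\Theta)$.

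Let $\mathcal G$ be a Green kernel, normalized so that
$\psi(x)=\int\psi\,\omega^2-\int\mathcal G(x,\cdot)\,dd^c\psi\wedge\omega$. Adding
a constant, we may assume that $\mathcal G$ is comparable to $d(x,y)^{-2}$; its
gradient is $O(d(x,y)^{-3})$. Put $U_T=\int\mathcal G(\cdot,y)\,d\sigma_T(y)$.

\begin{lemma}\label{L:heat}
Let $T$ be a positive pluriclosed current.
\begin{enumerate}
\item $T$ has finite energy.
\item For $r\le1/2$ the mean of $U_T$ on $B(x,r)$ is at most $C\|T\|\log(1/r)$,
where $C$ depends only on $X$. It is $o(\log(1/r))$ if and only if the Lelong
number of $T$ at $x$ vanishes.
\item If all the Lelong numbers of $T$ vanish, then $P_tT\geq-o(1)\omega$ as
$t\to0$, and $U_T=o(\log(1/r))$ uniformly on the set of points at distance at
least $r$ from the support of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a chart, the Euclidean mass of $T$ in a ball of radius $r$, divided by $r^2$,
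is increasing in $r$ \cite{Sk}. Hence $\sigma_T(B(x,r))\leq C\|T\|r^2$. If all the
Lelong numbers vanish then, by Dini's lemma, $\sigma_T(B(x,r))=o(r^2)$ uniformly
in $x$. The assertions about $U_T$ follow by integration in $r$.

The kernel of $P_t$ is a non-negative multiple of parallel transport, plus an
error $O(t^{-1}e^{-d(x,y)^2/4t}+t)$; see \cite[Chapter 2]{BGV}. Parallel
transport preserves positivity since $\omega$ is K\"ahler. Therefore
$P_tT\geq-C\|T\|\omega$ in general, and $P_tT\geq-o(1)\omega$ in case (3).
Finally, $Q(P_tT+C\|T\|\omega)\geq0$ bounds $P_t\beta$ in $L^2$, which
proves (1).
\end{proof}

We will use twice the following identity. If $\gamma$ is a smooth pluriclosed
form, $\psi$ is smooth, $G=\gamma+dd^c\psi$, and $\chi$ is Lipschitz and
piecewise smooth, then
\begin{equation}\label{E:parts}
\int\chi'(\psi)\,d\psi\wedge d^c\psi\wedge(\gamma+G)=\int\chi(\psi)(\gamma^2-G^2).
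\end{equation}
Indeed, $\int dd^c\Phi(\psi)\wedge(\gamma+G)=0$ for a primitive $\Phi$ of $\chi$.

\subsection{Duality}
We recall Sullivan's use of the Hahn--Banach theorem \cite{Su}.
\begin{quote}
$(*)$ Let $Y\subset X$ be compact, $\Theta$ a smooth form and $E$ a vector space
of smooth forms. Suppose that $\int T\wedge\Theta>0$ for every non-zero positive
current $T$ which is supported on $Y$ and annihilates $E$. Then some element of
$\Theta+E$ is positive definite along $Y$.
\end{quote}
The next two lemmas are variants of results of Lamari \cite{La} and Buchdahl
\cite{Bu}.

\begin{lemma}\label{L:Lamari}
If $\Theta$ is a current with class in $\cC$, then $\Theta+dd^c\psi\geq0$ for
some distribution $\psi$.
\end{lemma}

\begin{proof}
Otherwise a smooth form $\gamma$ strictly separates the closed affine space of
currents $\Theta+dd^c\psi$ from the compact convex set of positive currents of
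mass $Q(\Theta,\omega)$. This form is pluriclosed. After changing its sign and
adding a multiple of $\omega$, we have $\gamma>0$ and $Q(\Theta,\gamma)=0$. This
is absurd because $\gamma\in\cC$.
\end{proof}

\begin{lemma}\label{L:curves}
Let $\Theta$ be a smooth form with class in $\cC$. Then $\int_\Gamma\Theta>0$ for
all but finitely many irreducible curves $\Gamma$. If this inequality holds for
every irreducible curve contained in a compact set $Y$, then there is a smooth
function $w$ on $X$ with $\Theta+dd^cw>0$ along $Y$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:Lamari} to $\Theta-2c\omega$, with $c>0$ small, and then
Demailly's regularization \cite[Proposition 3.7]{De}. We get $\psi$ with
$\Theta+dd^c\psi\geq c\omega$, smooth outside a proper analytic set $Z$ and tending
to $-\infty$ along $Z$. Curves not contained in $Z$ have positive degree.

A positive pluriclosed current supported on $Z$ is a non-negative combination of
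the curves of $Z$, by Bassanelli's support theorem \cite{Ba} and the maximum
principle. So $(*)$ gives a smooth $v$ with $\Theta+dd^cv>0$ near $Y\cap Z$. Take
for $w$ a regularized maximum of $\psi$ and $v-B$, with $B$ large.
\end{proof}

\section{Currents supported on the boundary}

From now until the end of the proof of Theorem~\ref{T:Levi}, we assume that
$\partial\Omega$ contains no curve of negative self-intersection. Let
$\mathcal S$ be the set of positive pluriclosed currents of mass one supported on
$\partial\Omega$.

Every curve in $\partial\Omega$ lies in $\overline{\cC}$. By
Lemma~\ref{L:curves}, each $S\in\mathcal S$ is therefore positive on the smooth
elements of $\cC$. Thus $\mathcal S\subset\overline{\cC}$. If $Q$ vanishes on the
convex set $\mathcal S$, then all its elements have the same class in $\cH$. In
that case either all of them are closed or none is. If they are closed we are in
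alternative (3) of Theorem~\ref{T:Levi}; the class is nef because the currents
charge no negative curve \cite{De}. It remains to prove alternative (1) in the
following three cases.
\begin{enumerate}
\item[(A)] $\mathcal S$ is empty.
\item[(B)] There is $S\in\mathcal S$ with $Q(S)>0$.
\item[(C)] There is $S\in\mathcal S$ with $Q(S)=0$, and $\partial\Omega$ supports
no non-zero closed positive current.
\end{enumerate}
In cases (B) and (C) we fix such an $S$.

\begin{lemma}\label{L:Lelong}
In case {\rm(C)} all the Lelong numbers of $S$ vanish.
\end{lemma}

\begin{proof}
Let $x\in\partial\Omega$ and $a>0$. Take $\Theta=P_tS+a^2\omega$ with $t$ so small
that $Q(S,\Theta)\leq2a^2$. Note that $Q(\Theta)>a^2$. Let $\mu$ be the blow-up of
$x$, with exceptional curve $E$, and let $\theta_E$ be a smooth closed form in the
class of $E$. Then $\mu^*\Theta-a\theta_E$ lies in the cone $\cC$ of the blow-up
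and has degree $a$ on $E$. The only curve in $\mu^{-1}(\partial\Omega)$ is $E$.
Lemma~\ref{L:curves} thus yields a smooth function $\psi$ on $X\setminus\{x\}$
such that $\Theta+dd^c\psi\geq0$ near $\partial\Omega$, away from $x$, and
$\psi=\frac a\pi\log|z|+O(1)$ in a chart centered at $x$.

Fix a small ball $B$ around $x$. On $B$, replace $\psi$ by a regularized maximum
$\psi_r$ of $\psi$ and $\frac a{4\pi}\log(|z|^2+r^2)-k$. For a suitable constant
$k$, independent of $r\le 1$, the function $\psi_r$ equals $\psi$ near $\partial B$
and equals the second function on a fixed smaller ball. For small $r$ we get
\[
2a^2\geq\int S\wedge(\Theta+dd^c\psi_r)\geq c\,a\,r^{-2}\sigma_S(B(x,r))-C_\Theta\,\sigma_S(B),
\]
where $c>0$ depends only on the chart and $C_\Theta$ only on $\Theta$. Let
$r\to0$, then shrink $B$ to $x$, and finally let $a\to0$.
\end{proof}

In case (C) we can therefore choose $\nu_t\to0$ such that
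\[
S_t=P_tS+\nu_t\omega\geq0.
\]
These smooth pluriclosed forms tend to $S$ in $\cH$, and to zero locally
uniformly outside $\partial\Omega$. In particular $\int S_t^2\to0$, and
$Q(S,T)\geq0$ for every positive pluriclosed current $T$.

\begin{lemma}\label{L:rigid}
In case {\rm(C)}, if $\psi\in L^1$ and $S+dd^c\psi\geq0$, then $\psi$ is constant.
\end{lemma}

\begin{proof}
Local convolution shows that $S+dd^c\max(\psi,k)\geq0$ for every constant $k$. So
we may assume that $\psi$ is bounded below. Then $T=S+dd^c\psi$ satisfies
$U_T\leq U_S+O(1)$, and has no Lelong numbers by Lemma~\ref{L:heat}. Enlarging
$\nu_t$, we may assume that $T_t=S_t+dd^c\psi_t\geq0$, where $\psi_t=P_t\psi$.

Let $\Phi(s)=\log(1+e^s)$ and $R_t=\Phi''(\psi_t)\,d\psi_t\wedge d^c\psi_t$. Since
$0\leq\Phi'\leq1$,
\[
0\leq R_t\leq S_t+dd^c\Phi(\psi_t).
\]
So a subsequence converges to a positive current $R\leq S+dd^c\Phi(\psi)$. By
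\eqref{E:parts},
\[
\int R_t\wedge(S_t+T_t)\leq\int S_t^2\longrightarrow0.
\]
As $dR_t=\Phi''(\psi_t)\,d\psi_t\wedge(S_t-T_t)$, the Cauchy--Schwarz inequality
shows that $R$ is closed. Moreover $0\leq Q(S,R)\leq Q(S,S)=0$.

Write the Siu decomposition $R=\sum c_j[\Gamma_j]+R_0$. The class of $R_0$ is nef
\cite[Corollary 6.4]{De} and orthogonal to the harmonic part $\theta$ of $S$.
Since $S$ is not closed and $Q(S)=0$, we have $\int\theta^2>0$. The Hodge index
theorem gives $R_0=0$, so $R$ is singular with respect to Lebesgue measure.

Now let $\Lambda$ be a primitive of $\sqrt{\Phi''}$. It is bounded and strictly
increasing. The functions $\Lambda(\psi_t)$ converge weakly in $H^1$ to
$g=\Lambda(\psi)$, and lower semicontinuity gives $dg\wedge d^cg\leq R$. Hence
$dg=0$.
\end{proof}

\section{A barrier of controlled energy}\label{S:barrier}

In this section we are in case (C). By $(*)$ there is a smooth real $1$-form
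$\eta$ on $X$ with $(d\eta)^{1,1}>\omega$ along $\partial\Omega$. For $f\in H^1$
put
\[
\Xi(f)=(d(f\eta))^{1,1},\qquad \ell(f)=Q(S,\Xi(f)).
\]
The current $\Xi(f)$ is pluriclosed, has no harmonic part, and vanishes on any
open set where $f$ does. The map $\Xi$ is continuous from $H^1$ to $L^2$ and to
$\cH$. So $\ell$ is a continuous linear form on $H^1$, and $\ell(1)\geq1$.

\begin{prop}\label{P:barrier}
Let $L\subset\Omega$ be compact. There is $C>0$ such that, for every large $M$,
there are a function $u\geq0$ on $\Omega$ and a function $f\in H^1$ with the
following properties:
\begin{enumerate}
\item $dd^cu\geq-\omega$ on $\Omega$, and $u=0$ on $L$;
\item $f=0$ almost everywhere on $\{x\in\Omega:u(x)<M\}$;
\item $\ell(f)=1$ and $\|f\|_{H^1}^2\leq CM$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L'\subset\Omega$ be a compact neighborhood of $L$. The positive constants
$r,b,s,c,C$ below do not depend on the parameters $\varepsilon$ and $t$. We take
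$\varepsilon>0$ small, and then $t$ small in terms of $\varepsilon$. Consider the
positive pluriclosed form
\[
\gamma=\varepsilon^{-1}S_t+\varepsilon\omega,\qquad
\gamma^2=\varepsilon^{-2}S_t^2+2S_t\wedge\omega+\varepsilon^2\omega^2.
\]
We have $2\leq\int\gamma^2\leq3$, and $\gamma\leq2\varepsilon\omega$ on a fixed
neighborhood of $L'$. By the Hermitian Calabi--Yau theorem \cite{Ch,TW} there is a
smooth $\psi=\psi_t$ with
\[
G=\gamma+dd^c\psi>0,\qquad G^2=\Big(\int\gamma^2\Big)\omega^2,\qquad\max_{L'}\psi=0.
\]
The constant in this equation is determined by $\int G^2=\int\gamma^2$.

Let $x_0\in L'$ be a point where $\psi=0$. Take a coordinate ball $\{|z|\leq r\}$
of fixed small radius centered at $x_0$, and $b>0$ with $b\,dd^c|z|^2\leq\omega/2$.
At an interior maximum of $\psi-b|z|^2$ we would have $0<G\leq\omega$, whereas
$G^2\geq2\omega^2$. Hence $\psi(x_1)\geq br^2$ at some point $x_1$ with $|z|=r$.
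Put $s=br^2/3$. Since $dd^c\psi\geq-2\varepsilon\omega$ near $x_1$, the mean value
inequality gives $\int_{B(x_1,r)}(\psi-s)_+\,\omega^2\geq c$.

The measure $dd^c\psi\wedge\omega$ has mass at most $C/\varepsilon$. Together with
the normalization of $\psi$ and the mean value inequality, this bounds
$\|\psi\|_{L^1}$ and $\sup_{B(x_1,r)}\psi$ by a number $N$ which depends on
$\varepsilon$ but not on $t$. Put
\[
f_t=\min\big((\psi-s)_+,N\big),\qquad p_t=\int f_t\gamma^2.
\]
By \eqref{E:parts},
\begin{equation}\label{E:energy}
\int df_t\wedge d^cf_t\wedge\gamma+2\int f_t\,\omega^2\leq p_t .
\end{equation}
In particular $2c\leq p_t\leq3N$ and
$\|f_t\|^2_{H^1}\leq C(p_t/\varepsilon+p_t^2)$.

We now let $t\to0$ with $\varepsilon$ fixed. Since $\int S_t^2\to0$ and
$f_t\leq N$, the formula for $\gamma^2$ gives
\[
\int f_tS_t\wedge\omega\geq\Big(\frac12-\frac{\varepsilon^2}4\Big)p_t-o(1).
\]
Near $\partial\Omega$ we have $S_t\wedge d\eta\geq S_t\wedge\omega$, and elsewhere
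$S_t\to0$ uniformly. Also $\int df_t\wedge d^cf_t\wedge S_t\leq\varepsilon p_t$ by
\eqref{E:energy}. The Cauchy--Schwarz inequality now gives
\[
\ell(f_t)=\int S_t\wedge d(f_t\eta)+o(1)
\geq\Big(\frac12-\frac{\varepsilon^2}4\Big)p_t-C\sqrt{\varepsilon p_t}-o(1)\geq\frac{p_t}4,
\]
because $p_t\geq2c$ and $\varepsilon$ is small.

Along a subsequence, $\psi_t$ converges in $L^1$ to some $\psi_0$, $p_t$ converges
to some $p\geq2c$, and $f_t$ converges weakly in $H^1$ to
$f_0=\min((\psi_0-s)_+,N)$. We have $dd^c\psi_0\geq-\varepsilon\omega$ on $\Omega$,
$\psi_0\leq0$ on $L$, and $\ell(f_0)\geq p/4$. It suffices to take
$\varepsilon=s/M$, $u=(\psi_0)_+/\varepsilon$ and $f=f_0/\ell(f_0)$.
\end{proof}

\section{A key property of locally Stein domains}\label{S:key}

Let $\delta$ be the distance to $\partial\Omega$. By Takeuchi's theorem
\cite{Ta67,El}, $dd^c(-\log\delta)$ is bounded below near $\partial\Omega$ by a
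negative multiple of $\omega$. So there is a continuous exhaustion $\varphi$ of
$\Omega$ and a constant $A_0>0$ with
\[
\varphi\geq\max(0,1-\log\delta),\qquad dd^c\varphi\geq-A_0\omega.
\]
This is the only use we make of the hypothesis that $\Omega$ is locally Stein.

\subsection{Regularization}
The following lemma combines Kiselman's minimum principle \cite{Ki} with the
usual patching of local potentials, as in \cite{De}.

\begin{lemma}\label{L:Kiselman}
There is a constant $C_0\geq1$ with the following property. Let $0<a\leq1$ and
$b=\pm1$. Let $V,Y\subset X$ be open, and let $h$ be a continuous function on $Y$
with $dd^ch\geq-A_0\omega$, $e^{-h}\leq a$ and $B(x,e^{-h(x)})\subset V$ for
$x\in Y$. Let $v$ satisfy $dd^cv\geq b\omega$ on $V$, and suppose that
$\sup_{B(x,e^{-s})}v+as/2$ is bounded below for $x\in Y$ and $s\geq h(x)$. Put
\[
I(x)=\inf_{s\geq h(x)}\Big(\sup_{B(x,e^{-s})}v+as\Big).
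\]
Then there is a continuous function $\tilde v$ on $Y$ with
$I\leq\tilde v\leq I+C_0a$ and $dd^c\tilde v\geq(b-C_0a)\omega$.
\end{lemma}

\begin{proof}
Take finitely many charts $z_j$, defined on $\{|z_j|<5\}$, such that the sets
$\{|z_j|<1\}$ cover $X$. Write $\omega=dd^cp_j$ in these charts. Put
$h_j=h+A_0p_j+k$, where $k$ is a large constant. For $x\in Y$ with $|z_j(x)|<3$
define
\[
I_j(x)=bp_j(x)+\inf_{s>h_j(x)}\Big(\sup_{|z_j-z_j(x)|\leq e^{-s}}(v-bp_j)+as\Big).
\]
As a function of $(x,\zeta)$, with $s=\operatorname{Re}\zeta$, the expression in
parentheses is psh on the locally pseudoconvex set
$\{\operatorname{Re}\zeta>h_j(x)\}$. By the minimum principle
$dd^cI_j\geq b\omega$.

The same expression is convex in $s$, and the inclusions between nearby balls
show that it is continuous in $(x,s)$. Our lower bound confines the almost
minimizing values of $s$ to a locally bounded set. Hence $I_j$ is continuous.

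Euclidean and Riemannian balls are nested after a bounded shift of $s$, and $p_j$
varies by $O(a)$ on them. Thus $|I_j-I|\leq Ca$, with $C$ depending only on $X$
and $A_0$. Take the maximum of $I_j-Ca|z_j|^2$ over the indices with $|z_j|<3$. A
term with $|z_j|$ close to $3$ is dominated by one with $|z_i|<1$. So this
maximum, increased by $2Ca$, has the required properties.
\end{proof}

\subsection{Strictly psh functions with a small lower bound}

\begin{prop}\label{P:key}
In cases {\rm(B)} and {\rm(C)} there are a compact set $L_0\subset\Omega$ and a
constant $A>0$ with the following property. Given a compact set
$L\subset\Omega$ and $\kappa>0$, for every large $M$ there are continuous
functions $F$ on $\Omega$ and $W$ on $\{F<M\}\setminus L_0$ such that
\begin{enumerate}
\item $F\geq\varphi$, $dd^cF\geq-A\omega$, and $F\leq\varphi+A$ on $L$;
\item $dd^cW\geq\omega$, $W\geq-\kappa M$, and $W\leq\kappa M$ on $L\setminus L_0$.
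\end{enumerate}
\end{prop}

\begin{proof}
Put $\Theta_\infty=S$ in case (B). In case (C) put $\Theta_\infty=S+c_1\Xi(1)$,
with $c_1>0$ small. Since $\ell(1)>0$, in both cases $\Theta_\infty\in\cC$. Fix
$c>0$ with $\Theta_\infty-c\omega\in\cC$, and let $\alpha\in\cC$ be the harmonic
part of $\Theta_\infty-c\omega$.

By Lemma~\ref{L:curves} only finitely many irreducible curves have
$\int_\Gamma\alpha\leq0$. They have negative self-intersection, so none of them
lies in $\partial\Omega$. Choose an open set $U\Subset\Omega$ which meets all
those that meet $\Omega$. Then
\begin{equation}\label{E:alpha}
\int_\Gamma\alpha>0\quad\text{for every irreducible curve }\Gamma\subset\overline\Omega\setminus U.
\end{equation}
Let $L_0\subset\Omega$ be a compact neighborhood of $\overline U$.

Fix $L$ and a small $\kappa$. It is enough to prove (2) with $\kappa$ multiplied
by a constant independent of $L$, $\kappa$ and $M$. Below, limits are taken as
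$M\to\infty$, and ``bounded'' means bounded independently of $M$.

\smallskip
\emph{Step 1: the function $F$.}
Let $L'\subset\Omega$ be a compact set whose interior contains the closure of the
union of the balls $B(x,e^{-\varphi(x)})$, $x\in L$. Denote this closure by $L''$.
In case (C), take $u$ and $f=f_1$ from Proposition~\ref{P:barrier}, applied to
$L'$. In case (B), take $u=0$. Let $F=\tilde u$ be given by
Lemma~\ref{L:Kiselman} with $a=1$, $b=-1$ and $h=\varphi$. Then (1) holds with
$A=C_0+1$. Moreover, if $F(x)<M$ then $B(x,e^{-M})$ is contained in the open set
\[
V=\{y\in\Omega:\ u(y)<M,\ \delta(y)>e^{-M}\}.
\]
In case (C), Lemmas~\ref{L:heat} and~\ref{L:Lelong} give $\sup_VU_S=o(M)$. Steps 2
and 3 concern only this case.

\smallskip
\emph{Step 2: first improvement.}
Suppose that $f\in H^1$ satisfies $\ell(f)\geq1/2$ and $\|f\|^2_{H^1}\leq B$, with
$B\geq1$. Put $\lambda=c_2/B$, where $c_2>0$ is a small fixed constant. Then
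$Q(S+\lambda\Xi(f))\geq\lambda/2$, and so $S+\lambda\Xi(f)-\lambda\omega/4\in\cC$.
Lemma~\ref{L:Lamari} gives $\psi\in L^1$, of mean zero, with
\begin{equation}\label{E:round}
T=S+\lambda\Xi(f)-\tfrac\lambda4\omega+dd^c\psi\geq0,\qquad\|T\|\leq1.
\end{equation}
The function $4\psi/\lambda$ satisfies $dd^c(4\psi/\lambda)\geq\omega$ on any open
subset of $\Omega$ where $f$ vanishes.

Apply this to $f_1$, with $B=CM$, and put $\psi_1=4\psi/\lambda$. Here
$\lambda\Xi(f_1)\to0$ in $L^2$. The measures $dd^c\psi\wedge\omega$ have bounded
mass, so the functions $\psi$ are relatively compact in $L^1$. Their limits vanish
by Lemma~\ref{L:rigid}. Therefore $\psi_1/M\to0$ in $L^1$. We have
$dd^c\psi_1\geq\omega$ on $V$, and the mean value inequality gives
$\psi_1\leq\kappa M$ on $L''$ for large $M$.

Let $\chi(s)=\min(1,\max(0,1+s))$. If $dd^cg\wedge\omega$ is a measure, then
$\|d\chi(g)\|^2_{L^2}$ is at most a constant times its total variation. This
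follows by integration by parts, after smoothing $g$ with $P_t$. Hence
\[
f_2=\chi\big(\psi_1/(\kappa M)\big)
\]
is bounded in $H^1$ and tends to $1$ in $L^2$. So $f_2\to1$ weakly in $H^1$ and
$\ell(f_2)\to\ell(1)\geq1$. The function $f_2$ vanishes on the open set
$V_1=V\cap\{\psi_1<-\kappa M\}$.

\smallskip
\emph{Step 3: second improvement.}
Apply \eqref{E:round} to $f_2$, now with $\lambda$ independent of $M$, and put
$\psi_2=4\psi/\lambda$. Then $dd^c\psi_2\geq\omega$ on $V_1$. Both
$\|\psi_2\|_{L^1}$ and the mass of $dd^c\psi_2\wedge\omega$ are bounded. Since
$0\leq f_2\leq1$ and the gradient of $\mathcal G$ is integrable, Green's formula
gives
\begin{equation}\label{E:Green}
\psi=U_S-U_T+O(1).
\end{equation}
Thus $\psi_2\leq\kappa M$ on $V_1$ for large $M$. This time
\[
f_3=\chi\big(\psi_2/(\kappa M)\big)
\]
has energy $O(1/M)$, so it tends to $1$ \emph{strongly} in $H^1$. It vanishes on
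the open set $V_2=V_1\cap\{\psi_2<-\kappa M\}$.

\smallskip
\emph{Step 4: a potential of small mass.}
In case (C) put $\Theta_M=S+c_1\Xi(f_3)$. In case (B) put $\Theta_M=S$ and $V_2=V$.
In both cases $\Theta_M$ vanishes on $V_2$ and tends to $\Theta_\infty$ in $\cH$.
Choose $t$, independent of $M$, so that the smooth form
$\Theta=P_t(\Theta_\infty-c\omega)$ satisfies
$Q(\Theta_\infty-c\omega-\Theta)>-\kappa^2$. This form lies in $\cC$ and has
harmonic part $\alpha$. By \eqref{E:alpha} and Lemma~\ref{L:curves} there is a
smooth $w$ with $\Theta+dd^cw>0$ along $\overline\Omega\setminus U$.

The current $\Theta_M-c\omega-\Theta$ has no harmonic part, and its square exceeds
$-\kappa^2$ for large $M$. Adding $\kappa\omega$ brings it into $\cC$. So there is
$\psi$, of mean zero, with
\[
T=\Theta_M-\Theta-(c-\kappa)\omega+dd^c\psi\geq0,\qquad\|T\|=\kappa .
\]
We may assume $\kappa<c/2$. Then $\psi_3=\frac2c(\psi+w)$ satisfies
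$dd^c\psi_3\geq\omega$ on $V_2\setminus\overline U$. Formula \eqref{E:Green} holds
again. Hence, for large $M$,
\[
\psi_3\geq-\kappa M-\tfrac2cU_T\quad\text{almost everywhere}.
\]
It also shows that $\psi_3\leq\kappa M$ on $V_2\setminus\overline U$ in case (C),
and on $L''\setminus\overline U$ in case (B).

\smallskip
\emph{Step 5: gluing.}
We define a function $v$ on $V\setminus\overline U$. In case (B) let $v=\psi_3$. In
case (C) let
\[
v=\begin{cases}
\psi_1+\kappa M&\text{outside }V_1,\\
\max(\psi_1+\kappa M,\ \psi_2-\kappa M)&\text{on }V_1\setminus V_2,\\
\max(\psi_1+\kappa M,\ \psi_2-\kappa M,\ \psi_3-3\kappa M)&\text{on }V_2.
\end{cases}
\]
The first term is non-negative outside $V_1$, while the other two are non-positive
wherever they appear. The second term is at least $-2\kappa M$ on
$V_1\setminus V_2$, while the third is at most $-2\kappa M$. The gluing lemma for
psh functions therefore applies. In both cases
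\[
dd^cv\geq\omega,\qquad v\geq-4\kappa M-\tfrac2cU_T\ \text{ a.e.},\qquad
v\leq2\kappa M\ \text{ on }L''\setminus\overline U.
\]
Let $Y=\{F<M\}\setminus L_0$. For $x\in Y$ and $s\geq M$, with $M$ large, the ball
$B(x,e^{-s})$ lies in $V\setminus\overline U$. Since $\|T\|=\kappa$,
Lemma~\ref{L:heat}(2) gives
\[
\sup_{B(x,e^{-s})}v\geq-4\kappa M-C_1\kappa s,
\]
where $C_1$ is independent of $L$, $\kappa$ and $M$. Put $a=1/(2C_0)$ and assume
$C_1\kappa\leq a/2$. Apply Lemma~\ref{L:Kiselman} with $b=1$ and $h=M$, and set
$W=2(\tilde v-aM)$. Then $dd^cW\geq\omega$ and $W\geq-(8+2C_1)\kappa M$ on $Y$,
while $W\leq4\kappa M+1$ on $L\setminus L_0$.
\end{proof}

\section{Holomorphic convexity}

\subsection{Proof of Theorem \ref{T:Levi}}
In case (A), $(*)$ gives a smooth $w$ with $dd^cw>\omega$ near $\partial\Omega$.
Then $\varphi+(A_0+1)w$ is an exhaustion which is strictly psh outside a compact
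set, and we are done. This is Elencwajg's argument.

Consider cases (B) and (C). By Proposition~\ref{P:key} and a diagonal argument we
can choose, for every large integer $M$, functions $F_M$ and $W_M$ associated with
a compact set $L_M$ and a number $\kappa_M$. We can arrange that $\kappa_M\to0$
and that every compact subset of $\Omega$ lies in $L_M$ for all large $M$.

\smallskip
\emph{An exhaustion by convex domains.}
The function $\rho_M=F_M+(A+1)W_M$ is strictly psh on $\{F_M<M\}\setminus L_0$. For
large $M$ we have $\rho_M\geq F_M-M/4$, and $\rho_M<M/4$ on any given compact
subset of $\Omega$, outside $L_0$. Hence
\[
D_M=L_0\cup\{\rho_M<M/2\}
\]
is open and relatively compact in $\{F_M<M\}$. The function
$-\log(M/2-\max(\rho_M,M/4))$, extended by a constant across $L_0$, is an
exhaustion of $D_M$ which is strictly psh outside a compact set. So $D_M$ is a
modification of a Stein space. Every compact subset of $\Omega$ lies in $D_M$ for
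all large $M$.

\smallskip
\emph{A uniform bound for hulls.}
Let $L\subset\Omega$ be a compact neighborhood of $L_0$. For large $N$, let $Z$ be
the holomorphic hull of $L$ in $D_N$. We use the standard fact that
\begin{equation}\label{E:max}
\max_Zg=\max_Lg\quad\text{for every continuous psh function $g$ defined near $Z$.}
\end{equation}
Indeed, $Z$ is holomorphically convex, so $g$ agrees near $Z$ with a continuous
psh function on $D_N$. On the Remmert reduction of $D_N$, holomorphic and psh
hulls coincide \cite{Na,FN}.

We claim that there is $M_0$, depending on $L$ but not on $N$, such that for
$M\geq M_0$
\[
Z\subset\{F_{2M}<2M\}\quad\Longrightarrow\quad Z\subset\{F_M<M\}.
\]
The function $g=F_M+AW_{2M}$ is psh on $\{F_{2M}<2M\}\setminus L_0$. On
$L\setminus L_0$ it is at most
\[
B_M=\max_L\varphi+A+2A\kappa_{2M}M.
\]
So $\max(g,B_M)$ extends across $L_0$ as a psh function, equal to $B_M$ on $L$. By
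\eqref{E:max}, $g\leq B_M$ on $Z\setminus L_0$. Therefore
$F_M\leq B_M+2A\kappa_{2M}M$ on $Z$. This is less than $M$ when $M$ is large in
terms of $L$, which proves the claim.

Since $Z$ is compact, it lies in $\{F_M<M\}$ for all sufficiently large $M$. Start
from $M=2^jM_0$ with $j$ large and apply the claim $j$ times. We find
\[
Z\subset\{F_{M_0}<M_0\}\subset\{\varphi\leq M_0\},
\]
and the last set is compact and independent of $N$.

\smallskip
\emph{Conclusion.}
If $N$ and $N'$ are large, then $D_{N'}$ contains the hull of $L$ in $D_N$. Applying
\eqref{E:max} to $|h|$, for $h\in\mathcal O(D_{N'})$, and then exchanging $N$ and
$N'$, we see that the two hulls are equal. Thus $\Omega$ is exhausted by compact
sets $Z_j\subset\operatorname{int}Z_{j+1}$, each of which is holomorphically convex
in $D_N$ for all large $N$.

By the Oka--Weil theorem on the Remmert reduction of $D_N$, a function holomorphic
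near $Z_j$ is a uniform limit on $Z_j$ of functions holomorphic near $Z_{j+1}$.
Iterating with summable errors, it is a uniform limit on $Z_j$ of elements of
$\mathcal O(\Omega)$. Now let $x\in Z_k\setminus Z_j$. For large $N$ some
$h\in\mathcal O(D_N)$ satisfies $|h(x)|>\max_{Z_j}|h|$, and we can approximate $h$
on $Z_k$ by elements of $\mathcal O(\Omega)$. So each $Z_j$ is holomorphically
convex in $\Omega$. Hence $\Omega$ is holomorphically convex.

Finally, a compact curve $\Gamma\subset\Omega$ is disjoint from the support of $S$.
So $Q(S,\Gamma)=0$ and $\int_\Gamma\alpha=-c\int_\Gamma\omega<0$. There are only
finitely many such irreducible curves, and $\Omega$ has no compact component.
Therefore $\Omega$ is a modification of a Stein space. \qed

\subsection{Proof of Theorem \ref{T:coh}}
If $h^{1,1}(X)=1$, every non-zero closed positive current has positive
self-intersection. So alternatives (2) and (3) of Theorem~\ref{T:Levi} are
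excluded, and there is no curve to contract. If a K\"ahler form is exact near
$\partial\Omega$, then a closed positive current supported on $\partial\Omega$ has
mass zero. Again (2) and (3) are excluded. \qed

\medskip
Neither of these two alternatives can be dropped.

\begin{example}
The complement of a $(-1)$-curve is locally Stein. Its holomorphic functions are
constant, by Hartogs' theorem on the blow-down.
\end{example}

\begin{example}
Let $D_+-D_-$ be an $S^1$-flat divisor, where $D_+$ and $D_-$ are effective,
non-zero and disjoint. As in \cite{Pe}, it defines a function
$\Phi:X\to[0,\infty]$ whose logarithm is pluriharmonic outside $D_+\cup D_-$. For
$0<r<\infty$, the current $dd^c\max(\log\Phi,\log r)$ on $X\setminus D_-$ is closed,
positive and supported on $\{\Phi=r\}$. These currents are cohomologous and have
disjoint supports, so their class has square zero. The open set $\{1<\Phi<2\}$ is
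locally Stein. It contains infinitely many of these supports, and hence is not a
modification of a Stein space.
\end{example}

In the other direction, the complement of a curve of square zero can be Stein.
This happens in Serre's example of a ruled surface over an elliptic curve which
compactifies $\mathbb C^*\times\mathbb C^*$.

\section{The Complement of the Closure of a Leaf}

\subsection{A maximum principle}
Let $K$ be the closure of a union of leaves of $\cF$. No smooth psh function $g$
has a strict local maximum on $K$. To see this, suppose that it has one at a point
$p$, and take a chart $z$ centered at $p$. The point $p$ is not isolated in $K$.
So, for small $\varepsilon>0$, the function
$g+\varepsilon\log|z|+\varepsilon|z|^2$ has a local maximum on $K$ at a point
$q\neq p$ close to $p$. Singularities are isolated, so $q$ is a regular point of
$\cF$ and $K$ contains the plaque through $q$. This contradicts strict
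plurisubharmonicity.

In dimension two, this local maximum property of $K$ is equivalent to
$X\setminus K$ being locally Stein \cite{Sl}.

\subsection{Proof of Theorem \ref{T:leaves}}
We can apply Theorem~\ref{T:Levi} to $\Omega=X\setminus K$. The set
$\partial\Omega\subset K$ is compact, infinite and nowhere dense. Outside the
singularities it is a union of leaves. A curve contained in $\partial\Omega$ is
invariant, since otherwise the leaves through it would fill an open set. So
alternative (2) is excluded by the hypothesis.

By a theorem of Berndtsson and Sibony \cite[Theorem 1.4]{BS}, $\partial\Omega$
supports a non-zero positive pluriclosed current directed by $\cF$. Under
alternative (3) this current would be closed and of square zero, which is also
excluded. Hence $\Omega$ is a modification of a Stein space.

The compact curves of $\Omega$ are the finitely many curves contracted by its
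Remmert reduction. Suppose that the closure of a transcendental leaf lies in
$\Omega$. Using holomorphic functions on $\Omega$, choose a psh function near this
closure which is $-\infty$ exactly on those curves, and smooth and strictly psh
elsewhere. It has a finite maximum on the closure of the leaf. Subtracting a small
multiple of $|z|^2$, in a chart centered at a point where the maximum is attained,
we contradict the maximum principle above. \qed

\medskip
A compact set which contains a non-constant holomorphic disc centered at each of
its points satisfies the same maximum principle. So Theorem~\ref{T:Levi} also
applies to complements of laminations by Riemann surfaces, and in particular of
Levi-flat hypersurfaces, without any transverse regularity.

\end{document}
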